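\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\ovone}{\bar{1}}
\newcommand{\delb}{\overline{\partial}}
\newcommand{\delbb}{\overline{\partial}_{b}}
\newcommand{\ovX}{\overline{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1 \rvert}
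\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}

\title{Stability of CR embeddings and CR Paneitz operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We solve the stability problem for embeddings of closed strictly pseudoconvex CR three-manifolds.
	All CR embeddings of such a manifold persist under small embeddable deformations
	if and only if its normal Stein filling has at worst rational singularities.
	In particular, the boundary of a Stein manifold is always stable, as had been conjectured.
	We also show that every embeddable manifold has at least one stable embedding,
	and that the largest number of small eigenvalues of the Kohn Laplacian
	that a small embeddable deformation can create is the geometric genus.
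	The proofs start from the non-negativity of the CR Paneitz operator.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

A closed strictly pseudoconvex CR three-manifold is \emph{embeddable}
if its CR holomorphic functions embed it in some $\bbC^{N}$.
This property is reflected in the sign of the CR Paneitz operator $P$.
Takeuchi~\cite{Tak20} proved that $P \geq 0$ in the embeddable case.
Chanillo, Chiu, and Yang~\cite{CCY12} obtained the converse when the scalar curvature is positive,
and Ho and Takeuchi~\cite{HT26} found infinitely many negative eigenvalues of $P$
on a large family of non-embeddable tori.
The last two results come from playing $P$ against the small eigenvalues of the Kohn Laplacian.
Here we use this mechanism, with no curvature assumption, for the question that follows embeddability:
do the embeddings depend continuously on the CR structure?

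Let $(M, T^{1,0}M, \theta)$ be a closed connected embeddable pseudo-Hermitian three-manifold.
A \emph{deformation} is a smooth section $\varphi$ of $\Hom(T^{0,1}M, T^{1,0}M)$ with $\abs{\varphi} < 1$.
Its graph is the $(0,1)$-bundle of a strictly pseudoconvex CR manifold $M_{\varphi}$ with the same contact form,
and we call $\varphi$ embeddable if $M_{\varphi}$ is.
By Gray's theorem, every CR structure near $T^{1,0}M$ is of this form
up to a diffeomorphism near the identity.
A CR map $F \colon M \to \bbC^{N}$ is \emph{stable} if,
for every sequence of embeddable deformations $\varphi_{k} \to 0$ in $C^{\infty}$,
there are CR maps $F_{k} \colon M_{\varphi_{k}} \to \bbC^{N}$ with $F_{k} \to F$ in $C^{\infty}$.
If $F$ is an embedding, then so is $F_{k}$ for large $k$.
We say that $M$ is \emph{stable} if all its CR embeddings into complex Euclidean spaces are stable.

In dimensions at least five, Tanaka~\cite{Tan75} proved stability in smooth families
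along which the first Kohn--Rossi cohomology has constant dimension.
In dimension three this cohomology is infinite-dimensional.
Burns and Epstein~\cite{BE90} related stability to the absence of small eigenvalues of the Kohn Laplacian.
Lempert~\cite{Lem92,Lem94} proved stability for hypersurfaces in $\bbC^{2}$,
whereas Catlin and Lempert~\cite{CL92} found unstable circle bundles.
This led to the conjecture, recorded in~\cite{LS19}, that the boundary of any Stein manifold is stable.
There are stability results under hypotheses on a pseudoconcave cap~\cite{EH00},
under positivity of the CR Yamabe constant~\cite{CCY12,Tak20},
and for special deformations, such as CR families~\cite{LS19} and circle-invariant ones~\cite{HLM16}.

Our answer is in terms of the normal Stein space bounded by $M$.
Let $X$ be a resolution of this space.
The \emph{geometric genus}
\[
	p_{g}(M) = \dim H^{1}(X, \calO_{X})
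\]
is the sum of the geometric genera of the singular points.
It vanishes exactly when all these points are rational.
Write $\lambda_{1}(M) \leq \lambda_{2}(M) \leq \dotsb$ for the positive eigenvalues of the Kohn Laplacian,
repeated according to multiplicity.

\begin{theorem}
\label{thm:stability}
	For a closed connected embeddable pseudo-Hermitian three-manifold $M$, the following are equivalent.
	\begin{enumerate}
		\item[(i)] $M$ is stable.
		\item[(ii)] $\lambda_{1}(M_{\varphi})$ has a positive lower bound
			as $\varphi$ ranges over the embeddable deformations in some $C^{\infty}$-neighborhood of $0$.
		\item[(iii)] $p_{g}(M) = 0$; that is, the normal Stein filling of $M$ has at worst rational singularities.
	\end{enumerate}
\end{theorem}

This proves the conjecture above.
In the Stein case, the deformed structures can even be realized in the original surface.

\begin{corollary}
\label{cor:Stein}
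	Let $M$ bound a relatively compact strictly pseudoconvex domain in a Stein surface $Y$.
	If $\varphi_{k} \to 0$ in $C^{\infty}$ are embeddable deformations,
	then for large $k$ there are CR embeddings $M_{\varphi_{k}} \to Y$
	that converge in $C^{\infty}$ to the inclusion.
\end{corollary}

When $p_{g}(M) > 0$, some embedding is unstable.
However, this can always be avoided by a better choice of the embedding.

\begin{theorem}
\label{thm:stable-embedding}
	Every closed connected embeddable strictly pseudoconvex CR three-manifold
	has a stable CR embedding into some $\bbC^{N}$.
\end{theorem}

Behind these results is a sharp count of small eigenvalues.
Let $n_{c}(M)$ be the number of indices $j$ with $\lambda_{j}(M) \leq c$.

\begin{theorem}
\label{thm:count}
	Let $M$ be as in Theorem~\ref{thm:stability} and let $0 < c < \lambda_{1}(M)$.
	Every embeddable deformation $\varphi$ with sufficiently small $C^{4}$-norm satisfies
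	\begin{equation}
	\label{eq:count}
		n_{c}(M_{\varphi}) + p_{g}(M_{\varphi}) \leq p_{g}(M).
	\end{equation}
	Moreover, there are embeddable deformations $\varphi_{k} \to 0$ in $C^{\infty}$ such that
	$p_{g}(M_{\varphi_{k}}) = 0$ and $\lambda_{j}(M_{\varphi_{k}}) \to 0$ for $1 \leq j \leq p_{g}(M)$.
\end{theorem}

Thus $p_{g}$ is upper semicontinuous,
which is a CR counterpart of Elkik's theorem~\cite{Elk78} on flat families of singularities.
Together with Theorem~\ref{thm:stability},
it also follows that the stable structures are open and dense among the embeddable ones.

The closest earlier result is due to Epstein.
For small $\varphi$, the small eigenvalues are counted by his relative index of Szeg\H{o} projections~\cite{Eps98}.
His proof of the relative index conjecture~\cite{Eps12} bounds the sum of this index and $p_{g}(M_{\varphi})$ by
\begin{equation}
\label{eq:Epstein}
	p_{g}(M) + \frac{\sign(X) + \chi(X) + b_{1}(M) - 1}{4}.
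\end{equation}
The topological term is non-negative, and it is unbounded even among Stein domains (Example~\ref{ex:Fermat}).
Theorem~\ref{thm:count} removes it.
The deformations that attain equality are those of Bogomolov and de Oliveira~\cite{BdO97}.

The difficulty is that the fillings $X_{k}$ of a sequence $M_{\varphi_{k}}$ do not come in a family,
and nothing relates them to $X$ in advance.
The inequality $P \geq 0$ gives compactness for the $(0,1)$-forms attached to small eigenvalues.
We prove a weighted form of this inequality on $X_{k}$ whose constants depend only on boundary data.
It implies that every limit form annihilates the holomorphic two-forms of $X$,
and hence comes from $H^{1}(X, \calO_{X})$.

The rest of the paper runs as follows.
Section~\ref{section:CR} fixes notation and collects analytic facts.
Section~\ref{section:Paneitz} contains the weighted inequality,
and Section~\ref{section:limits} applies it to sequences of embeddable deformations.
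We prove Theorem~\ref{thm:count} in Section~\ref{section:eigenvalues},
and the other results in Section~\ref{section:stable}.
Sections~\ref{section:examples} and~\ref{section:remarks} give examples and two open problems.

\section{CR manifolds}
\label{section:CR}

Throughout, $M$ is a closed connected strictly pseudoconvex CR three-manifold with contact form $\theta$.
We orient $M$ and integrate functions by means of $\theta \wedge d\theta$.
We use admissible frames $(T, Z_{1}, Z_{\ovone})$ whose dual coframes satisfy
\[
	d\theta = \I\, \theta^{1} \wedge \theta^{\ovone},
	\qquad
	d\theta^{1} = \theta^{1} \wedge \omega_{1}^{\ 1} + A_{\ovone\ovone}\, \theta \wedge \theta^{\ovone},
\]
so all indices may be written as subscripts.
Indices after a comma are Tanaka--Webster derivatives, the index $0$ refers to $T$,
and the comma is dropped for functions.
A section $\tau_{1}\theta^{1}$ of $(T^{1,0}M)^{\ast}$ satisfies
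\begin{equation}
\label{eq:commutation}
	\int_{M} \tau_{1,\ovone} = 0,
	\qquad
	\tau_{1,1\ovone} - \tau_{1,\ovone 1} = \I\, \tau_{1,0} + \Scal \cdot \tau_{1},
\end{equation}
where $\Scal$ is the Tanaka--Webster scalar curvature~\cite{Lee88}.

A \emph{$(0,1)$-form on $M$} is a section $v = v_{\ovone}\theta^{\ovone}$ of $(T^{0,1}M)^{\ast}$,
and $\bar{v}_{1}$ denotes the conjugate of $v_{\ovone}$.
We have $\delbb u = u_{\ovone}\theta^{\ovone}$ and $\delbb^{\ast} v = - v_{\ovone,1}$.
The Kohn Laplacian and the CR Paneitz operator are
\[
	\Box_{b} = \delbb^{\ast}\delbb,
	\qquad
	P u = (u_{\ovone 1 1} + \I A_{11} u_{\ovone})_{,\ovone}.
\]

For an integer $s \geq 0$, let $W^{s}$ be the Folland--Stein space of functions or sections
with $s$ horizontal derivatives in $L^{2}$.
Its norm is $\norm{\cdot}_{s}$, and $\norm{\cdot} = \norm{\cdot}_{0}$.
Up to equivalence of norms, it depends only on $\Ker\theta$.
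The inclusion $W^{s+1} \subset W^{s}$ is compact, and $W^{3} \subset C^{0}$~\cite{FS74}.
Hence $W^{2r+3} \subset C^{r}$, and the Leibniz rule shows that $W^{s}$ is an algebra for $s \geq 5$.

From now on $M$ is embeddable.
Then $\delbb$ has closed range in $L^{2}$~\cite{Koh86},
and the positive spectrum of $\Box_{b}$ consists of eigenvalues $\lambda_{j}(M) \to \infty$
with smooth orthonormal eigenfunctions $u_{j}$~\cite[Theorem 1.3]{BE90}.
The forms $\delbb u_{j}$ are an orthogonal basis of $\Ran\delbb$.
Therefore
\begin{equation}
\label{eq:min-max}
	\lambda_{j}(M) = \min_{V} \max_{0 \neq v \in V} \frac{\norm{\delbb^{\ast} v}^{2}}{\norm{v}^{2}},
\end{equation}
where $V$ runs over the $j$-dimensional subspaces of $W^{1} \cap \Ran\delbb$.

Let $S$ and $\Pi$ be the orthogonal projections onto $\Ker\delbb$ and $\Ker\delbb^{\ast}$,
and let $G$ be the partial inverse of $\delbb$.
Thus
\begin{equation}
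\label{eq:Hodge}
	G\delbb = I - S, \qquad \delbb G = I - \Pi, \qquad S G = 0, \qquad \Ker G = \Ker\delbb^{\ast}.
\end{equation}
By \cite[Theorem 25.20]{BG88},
$S$ and the partial inverse of $\Box_{b}$ are Heisenberg pseudodifferential operators of orders $0$ and $-2$.
Consequently $S$ and $\Pi$ are bounded on $W^{s}$, and $G \colon W^{s} \to W^{s+1}$ is bounded, for every $s$.

Let $\calO$ be the algebra of smooth CR holomorphic functions.
Let $\calK$ be the $\calO$-module of smooth closed two-forms of the shape $\sigma = \sigma_{1}\,\theta \wedge \theta^{1}$.
Closedness means $\sigma_{1,\ovone} = 0$.
So $\sigma \mapsto \overline{\sigma_{1}}\,\theta^{\ovone}$ identifies $\calK$ antilinearly
with the smooth elements of $\Ker\delbb^{\ast}$,
and it turns the pairing $\int_{M} v \wedge \sigma$ into a constant multiple of the $L^{2}$ inner product.
We write $\calO^{s}$ and $\calK^{s}$ for the spaces of solutions of the same equations in $W^{s}$.
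Since $\calO^{s} = S W^{s}$, the algebra $\calO$ is dense in $\calO^{s}$.

\begin{lemma}
\label{lem:division}
	Let $\calL$ be $\calO$ or $\calK$, and let $\sigma^{1}, \dots, \sigma^{n} \in \calL$ have no common zero.
	There are operators $B_{j} \colon \calL^{s} \to \calO^{s}$ and $\Theta \colon \calL^{s} \to \calL^{s+1}$,
	bounded for all $s$, such that
	\[
		\sigma = \sum_{j} (B_{j}\sigma)\,\sigma^{j} + \Theta\sigma.
	\]
	Moreover, $\sum_{j} \calO\sigma^{j}$ has finite codimension in $\calL$.
\end{lemma}

\begin{proof}
	Choose smooth sections $b_{j}$ of the dual line bundle with $\sum_{j} b_{j}(\sigma^{j}) = 1$,
	so that $\sigma = \sum_{j} b_{j}(\sigma)\sigma^{j}$.
	Put $B_{j}\sigma = S(b_{j}(\sigma))$ and $\Theta\sigma = \sum_{j} (G\delbb(b_{j}(\sigma)))\,\sigma^{j}$.
	The identity follows from \eqref{eq:Hodge}, and it shows that $\Theta$ preserves $\calL^{s}$.
	For $\sigma \in \calL^{s}$, the form $\delbb(b_{j}(\sigma))$ contains no derivative of $\sigma$,
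	so $\Theta$ gains one derivative.
	In particular $\Theta$ is compact on $\calL^{0}$, and $(I - \Theta)\calL^{0}$ has finite codimension in $\calL^{0}$.
	If $(I - \Theta)\sigma$ is smooth, then so is $\sigma$, by induction on $s$.
	Hence $(I - \Theta)\calL \subset \sum_{j}\calO\sigma^{j}$ has finite codimension in $\calL$.
\end{proof}

We shall also need an inequality of Hardy type.

\begin{lemma}
\label{lem:Hardy}
	Let $g \in \calO$ satisfy $Z_{1} g \neq 0$ on $\{g = 0\}$, and let $0 < \eta \leq 1$.
	Then $\abs{g}^{\eta - 1} v \in L^{2}$ for every $(0,1)$-form $v \in W^{1}$.
\end{lemma}

\begin{proof}
	There is a smooth section $Z$ of $T^{1,0}M$ such that $\zeta = Z g$ takes values in $[0,1]$
	and equals $1$ near $\{g = 0\}$.
	Set $r = (\abs{g}^{2} + t)^{1/2}$ for $0 < t \leq 1$.
	Since $Z\bar{g} = 0$,
	\[
		Z(g r^{2\eta - 2})
		= \zeta \bigl( r^{2\eta - 2} + (\eta - 1)\abs{g}^{2} r^{2\eta - 4} \bigr)
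		\geq \eta\zeta r^{2\eta - 2}.
	\]
	Multiply by $\abs{v}^{2}$ and integrate by parts.
	This gives
	\[
		\eta \int_{M} \zeta r^{2\eta - 2}\abs{v}^{2} \leq C \norm{r^{\eta - 1} v}\,\norm{v}_{1}
	\]
	with $C$ independent of $t$.
	The function $(1 - \zeta) r^{2\eta - 2}$ is bounded uniformly in $t$,
	so $\norm{r^{\eta - 1} v} \leq C'\norm{v}_{1}$.
	Now let $t \to 0$.
\end{proof}

\section{CR Paneitz operator and fillings}
\label{section:Paneitz}

By \cite{HL75} and \cite[Theorem 8.1]{Lem95},
$M$ bounds a relatively compact strictly pseudoconvex domain $X$ in a smooth complex surface.
After blowing down, we assume that $X$ contains no exceptional curve of the first kind,
and we call $X$ the \emph{filling} of $M$.
Its Remmert reduction $\varpi \colon X \to X_{0}$ is the minimal resolution of the normal Stein filling.
Forms on $\ovX$ are understood to be smooth up to the boundary.
For a $(0,1)$-form $a$ on $\ovX$, let $a_{b}$ be its restriction to $T^{0,1}M$.

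We use the following standard consequences of the solution of the $\delb$-Neumann problem;
see \cite{KR65} and \cite[Chapters IV and V]{FK72}.
\begin{enumerate}
	\item[(F1)] Every $f \in \calO$ extends uniquely to a holomorphic function on $\ovX$, again denoted by $f$.
	\item[(F2)] The Dolbeault cohomology $H^{p,1}(\ovX)$ is finite-dimensional and isomorphic to $H^{1}(X, \Omega^{p}_{X})$.
	\item[(F3)] A form $\sigma \in \calK$ is the pull-back of a holomorphic two-form on $\ovX$ if and only if
		$\int_{M} a \wedge \sigma = 0$ for all $\delb$-closed $(0,1)$-forms $a$ on $\ovX$.
	\item[(F4)] A $\delb$-closed $(0,1)$-form $a$ on $\ovX$ with $a_{b} = 0$ is $\delb$-exact.
\end{enumerate}
In (F4), the obstruction lies in the dual of $H^{2,1}(\ovX)$,
which is zero by the Grauert--Riemenschneider theorem~\cite{GR70}.

Define
\[
	\calB = \{ a_{b} \mid a \text{ is a $\delb$-closed $(0,1)$-form on } \ovX \},
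	\qquad
	\calH = \Pi\calB.
\]
By \eqref{eq:Hodge}, we have the orthogonal decomposition $\calB = \delbb C^{\infty}(M) \oplus \calH$.
Let $\fraka \subset \calO$ be the annihilator of the $\calO$-module $H^{1}(X, \calO_{X})$.

\begin{lemma}
\label{lem:H}
	\textup{(i)} $\dim\calH = p_{g}(M)$.

	\textup{(ii)} If $v \in L^{2}$ satisfies $\int_{M} v \wedge \sigma = 0$
	for all holomorphic two-forms $\sigma$ on $\ovX$, then $\Pi v \in \calH$.

	\textup{(iii)} The elements of $\fraka$ have no common zero on $M$,
	and $\Pi(f v) = 0$ for $f \in \fraka$ and $v \in \calH$.
\end{lemma}

\begin{proof}
	(i) The map $a \mapsto \Pi a_{b}$ induces a surjection $H^{0,1}(\ovX) \to \calH$.
	If $\Pi a_{b} = 0$, extend $G a_{b}$ to a smooth function $u$ on $\ovX$.
	Then $(a - \delb u)_{b} = 0$, so $a$ is exact by (F4).

	(ii) Let $V$ be the orthogonal complement of $\calH$ in $\Ker\delbb^{\ast}$.
	Its smooth elements are dense in it, since $\Pi$ preserves smoothness.
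	They are orthogonal to $\calB$, so by (F3) they correspond to holomorphic two-forms on $\ovX$.
	Hence $v \perp V$.

	(iii) The module $H^{1}(X, \calO_{X})$ is the sum of the stalks of $R^{1}\varpi_{\ast}\calO_{X}$
	at the singular points of $X_{0}$, and these stalks have finite length.
	So if $f \in \calO$ vanishes at these points, then a power of $f$ lies in $\fraka$.
	Working on the Remmert reduction of a slightly larger domain,
	we find such an $f$ that is non-zero at any prescribed point of $M$.
	The last assertion holds because $f a$ is $\delb$-exact whenever $f \in \fraka$ and $\delb a = 0$.
\end{proof}

For a $(0,1)$-form $v$ on $M$, set
\[
	P[v] = 2\norm{v_{\ovone,1}}^{2} - \norm{v_{\ovone,\ovone}}^{2} - \int_{M}\Scal\,\abs{v}^{2},
	\qquad
	\calN(v) = \norm{v} + \norm{\delbb^{\ast} v}.
\]
The Bochner formula of \cite{CCY12} says that $P[\delbb u] = \int_{M} (P u)\,\bar{u}$.
The next proposition therefore extends the non-negativity of $P$ from exact forms to all of $\calB$.
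The idea of combining a harmonic extension with the Hodge--Riemann relation is taken from \cite{Tak20}.

\begin{proposition}
\label{prop:Paneitz}
	For each $v \in \calB$, there is a $\delb$-closed $(0,1)$-form $a$ on $\ovX$
	with $a_{b} = v$ and $da \wedge d\bar{a} \leq 0$.
	With $w = a(T)$, one has
	\begin{equation}
	\label{eq:Paneitz}
		P[v] = \norm{w - \I\, v_{\ovone,1}}^{2} - \int_{X} da \wedge d\bar{a} \geq 0.
	\end{equation}
	Consequently, with a constant $C$ depending only on an upper bound for $\abs{\Scal}$,
	\begin{equation}
	\label{eq:energy}
		\norm{v}_{1}^{2} + \norm{w}^{2} + \int_{X}\abs{da \wedge d\bar{a}} \leq C\calN(v)^{2}.
	\end{equation}
\end{proposition}

\begin{proof}
	Take a $\delb$-closed $a'$ with $a'_{b} = v$, and a Hermitian form $\omega$ on $\ovX$.
	The operator $u \mapsto \I\,\omega \wedge \partial\delb u / \omega^{2}$
	is real and elliptic, with no term of order zero.
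	So the Dirichlet problem $\omega \wedge \partial\delb u = - \omega \wedge \partial a'$, $u|_{M} = 0$,
	has a smooth solution.
	For $a = a' + \delb u$, the form $da = \partial a$ is primitive of type $(1,1)$.
	Hence $da \wedge d\bar{a} \leq 0$.

	The pull-back of $a$ to $M$ is $v_{\ovone}\theta^{\ovone} + w\theta$.
	The structure equations give
	\[
		d\bar{a} \equiv (\I\,\bar{w} - \bar{v}_{1,\ovone})\,\theta^{1} \wedge \theta^{\ovone}
			+ (\bar{v}_{1,0} - Z_{1}\bar{w})\,\theta \wedge \theta^{1}
		\quad \text{modulo } \theta \wedge \theta^{\ovone}
	\]
	on $M$.
	Since $\theta \wedge \theta^{1} \wedge \theta^{\ovone} = - \I\,\theta \wedge d\theta$,
	we obtain from \eqref{eq:commutation} that
	\begin{equation}
	\label{eq:boundary-form}
	\begin{split}
		a \wedge d\bar{a}
		= \bigl( & \abs{w}^{2} + \I\, w\,\bar{v}_{1,\ovone} + \I\, v_{\ovone} Z_{1}\bar{w} \\
			& - v_{\ovone}\bar{v}_{1,1\ovone} + v_{\ovone}\bar{v}_{1,\ovone 1} + \Scal\,\abs{v}^{2} \bigr)\,
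			\theta \wedge d\theta.
	\end{split}
	\end{equation}
	Integrating the third, fourth, and fifth terms by parts yields
	\[
		\int_{M} a \wedge d\bar{a} = \norm{w - \I\, v_{\ovone,1}}^{2} - P[v].
	\]
	Stokes' theorem now gives \eqref{eq:Paneitz}, and \eqref{eq:energy} follows from the definition of $P[v]$.
\end{proof}

We now insert a weight, in the spirit of \cite{DF83,OT87}.
For a form $\tau$ of type $(2,0)$ or $(0,2)$ on $\ovX$,
let $\abs{\tau}^{2}$ denote the non-negative four-form $\tau \wedge \bar{\tau}$; no metric is involved.
Set
\[
	\psi_{\eps}(z) = \frac{\eps^{2}}{(\abs{z}^{2} + \eps^{2})^{2}},
\]
and write $\abs{dh} = \abs{Z_{1} h} + \abs{T h}$ on $M$ for $h \in \calO$.

\begin{proposition}
\label{prop:weighted}
	Let $v$ and $a$ be as in Proposition~\ref{prop:Paneitz}.
	Let $h \in \calO$ satisfy $\abs{h} \leq 1$, and let $0 < \eps \leq 1/2$.
	Then
	\[
		\int_{X}\psi_{\eps}(h)\,\abs{d\bar{h} \wedge a}^{2}
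		\leq C\abs{\log\eps}\,\calN(v)^{2}
			+ C\calN(v)\,\Bigl\lVert \frac{\abs{h}\,\abs{dh}}{\abs{h}^{2} + \eps^{2}}\, v \Bigr\rVert,
	\]
	where $C$ depends only on an upper bound for $\abs{\Scal}$.
\end{proposition}

\begin{proof}
	Put $\mu = \log(\abs{h}^{2} + \eps^{2})$.
	The maximum principle gives $\abs{\mu} \leq 2\abs{\log\eps}$ on $\ovX$.
	Moreover,
	\[
		\partial\mu = \frac{\bar{h}\,dh}{\abs{h}^{2} + \eps^{2}},
		\qquad
		\delb\partial\mu = \psi_{\eps}(h)\,d\bar{h} \wedge dh.
	\]
	The forms $\delb\mu \wedge a \wedge d\bar{a}$ and $\partial\mu \wedge da \wedge \bar{a}$ vanish,
	being of types $(1,3)$ and $(3,1)$.
	Hence
	\[
		d(\mu\, a \wedge d\bar{a} - \partial\mu \wedge a \wedge \bar{a})
		= \mu\, da \wedge d\bar{a} + \psi_{\eps}(h)\,\abs{d\bar{h} \wedge a}^{2},
	\]
	and the integral to be estimated equals
	\[
		- \int_{X}\mu\, da \wedge d\bar{a} + \int_{M}\mu\, a \wedge d\bar{a} - \int_{M}\partial\mu \wedge a \wedge \bar{a}.
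	\]
	The first term is at most $C\abs{\log\eps}\,\calN(v)^{2}$ by \eqref{eq:energy}.
	In the second, insert \eqref{eq:boundary-form} and integrate the same three terms by parts.
	Each of them contains an undifferentiated factor $v_{\ovone}$, so the result is bounded by
	\[
		C\abs{\log\eps}\,(\norm{v}_{1} + \norm{w})^{2} + C\norm{\abs{Z_{1}\mu}\, v}\,(\norm{v}_{1} + \norm{w}).
	\]
	The third integrand is bounded by
	$C\abs{h}\,\abs{dh}\,(\abs{h}^{2} + \eps^{2})^{-1}\abs{v}\,(\abs{v} + \abs{w})$.
	We conclude by \eqref{eq:energy} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Limits of embeddable deformations}
\label{section:limits}

For a deformation $\varphi$, the map
\[
	Z_{\ovone} \mapsto Z_{\ovone}^{\varphi} = (1 - \abs{\varphi}^{2})^{-1/2}(Z_{\ovone} + \varphi(Z_{\ovone}))
\]
is a unitary isomorphism $T^{0,1}M \to T^{0,1}M_{\varphi}$.
We use it to identify $(0,1)$-forms on $M_{\varphi}$ with those on $M$.
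The operator $\delbb$ of $M_{\varphi}$ then becomes $D_{\varphi} u = (Z_{\ovone}^{\varphi} u)\,\theta^{\ovone}$,
and we write $D = D_{0}$.
For small $\varphi$,
\begin{equation}
\label{eq:perturbation}
	\norm{(D_{\varphi} - D) u}_{s-1} \leq C_{s}\norm{\varphi}_{C^{s-1}}\norm{u}_{s},
	\qquad
	\norm{(D_{\varphi}^{\ast} - D^{\ast}) v} \leq C\norm{\varphi}_{C^{1}}\norm{v}_{1}.
\end{equation}
The symbols $S$, $G$, $\Pi$, and $\norm{\cdot}_{s}$ continue to refer to $M$.
For embeddable $\varphi$, the objects $X_{\varphi}$, $\calO_{\varphi}$, $\calB_{\varphi}$, and $\calH_{\varphi}$
are those of $M_{\varphi}$.
Along a sequence, we shorten the subscript $\varphi_{k}$ to $k$.

Let $\calB^{1}_{\varphi}$ be the closure of $\calB_{\varphi}$ in $W^{1}$; it contains $D_{\varphi}W^{2}$.
If $\varphi$ is $C^{2}$-small, then the scalar curvature of $M_{\varphi}$ is uniformly bounded,
and its $W^{1}$-norm is uniformly equivalent to that of $M$.
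So \eqref{eq:energy} gives
\begin{equation}
\label{eq:uniform}
	\norm{v}_{1} \leq C(\norm{v} + \norm{D_{\varphi}^{\ast} v}), \qquad v \in \calB^{1}_{\varphi},
\end{equation}
with $C$ independent of the embeddable deformation $\varphi$.

We next set up a perturbation scheme of the kind used in \cite{BE90,Eps98}.
Fix $s \geq 5$ and let $\varphi$ be $C^{s-1}$-small.
Then $S + G D_{\varphi} = I + G(D_{\varphi} - D)$ has an inverse $R_{\varphi}$ on each of $W^{1}, \dots, W^{s}$.
Put
\[
	E_{\varphi} = D_{\varphi}R_{\varphi} \colon \calO^{s} \to L^{2},
	\qquad
	\Pi_{\varphi} = I - D_{\varphi}R_{\varphi}G \colon L^{2} \to L^{2}.
\]
As $\varphi \to 0$ in $C^{s-1}$, we have $R_{\varphi} \to I$ and $\Pi_{\varphi} \to \Pi$ in operator norm.
If $f \in \calO^{s}$ and $u = R_{\varphi} f$, then $f = S u + G D_{\varphi} u$.
Applying $S$ gives $f = S u$, and so $G D_{\varphi} u = 0$.
Thus
\begin{equation}
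\label{eq:range}
	\Ran E_{\varphi} \subset \Ker D^{\ast} \cap D_{\varphi}W^{s}.
\end{equation}
For any $u \in W^{s}$, applying $D_{\varphi}$ to $u = R_{\varphi}S u + R_{\varphi}G D_{\varphi} u$ gives
\begin{equation}
\label{eq:ES}
	E_{\varphi}S u = \Pi_{\varphi}D_{\varphi} u.
\end{equation}
In particular, $S$ maps $\calO^{s}_{\varphi}$ into $\Ker E_{\varphi}$,
while $R_{\varphi}$ maps $\Ker E_{\varphi}$ into $\calO^{s}_{\varphi}$.
Recall that $\calO_{\varphi}$ is dense in $\calO^{s}_{\varphi}$ when $\varphi$ is embeddable.
Hence, for embeddable $\varphi_{k} \to 0$ in $C^{s-1}$ and $f \in \calO^{s}$,
\begin{equation}
\label{eq:distance}
	\operatorname{dist}_{W^{s}}(f, \calO_{k}) \to 0
	\quad \Longleftrightarrow \quad
	\operatorname{dist}_{W^{s}}(f, \Ker E_{k}) \to 0.
\end{equation}

\begin{lemma}
\label{lem:rank}
	For embeddable and $C^{s-1}$-small $\varphi$, the rank of $E_{\varphi}$ is uniformly bounded, and
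	$\norm{D_{\varphi}^{\ast} v} \leq C\norm{\varphi}_{C^{1}}\norm{v}$ for all $v \in \Ran E_{\varphi}$.
\end{lemma}

\begin{proof}
	By \eqref{eq:perturbation} and \eqref{eq:range},
	we have $\norm{D_{\varphi}^{\ast} v} \leq C\norm{\varphi}_{C^{1}}\norm{v}_{1}$ on $\Ran E_{\varphi}$.
	Inserting this in \eqref{eq:uniform} gives $\norm{v}_{1} \leq C\norm{v}$ there.
	Both claims follow, the first by the compactness of $W^{1} \subset L^{2}$.
\end{proof}

For the rest of this section, $\varphi_{k}$ are embeddable deformations tending to $0$ in $C^{4}$.

\begin{lemma}
\label{lem:algebra}
	After passing to a subsequence, the unital subalgebra
	\[
		\calA = \{ f \in \calO \mid f_{k} \to f \text{ in $C^{1}(M)$ for some } f_{k} \in \calO_{k} \}
	\]
	has finite codimension in $\calO$.
\end{lemma}

\begin{proof}
	Take $s = 5$.
	By Lemma~\ref{lem:rank}, we may assume that the orthogonal complement of $\Ker E_{k}$ in $\calO^{5}$
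	has an orthonormal basis $e_{1,k}, \dots, e_{r,k}$ with $r$ independent of $k$,
	and that $e_{i,k}$ converges weakly to some $e_{i}$.
	If $f \in \calO$ is orthogonal to $e_{1}, \dots, e_{r}$, then its distance from $\Ker E_{k}$ tends to $0$.
	So $f \in \calA$ by \eqref{eq:distance} and $W^{5} \subset C^{1}$.
\end{proof}

The algebra $\calA$ may fail to separate points, even on $M$.
Nevertheless, it produces all of $\calK$ up to a mild denominator.

\begin{lemma}
\label{lem:denominator}
	Let $\calA \subset \calO$ be a unital subalgebra of finite codimension.
	There are a non-constant $g \in \calO$ and $c_{1}, \dots, c_{m} \in \bbC$, not necessarily distinct,
	with the following properties.
	\begin{enumerate}
		\item[(i)] $Z_{1} g \neq 0$ at every point of $M$ where $g \in \{c_{1}, \dots, c_{m}\}$.
		\item[(ii)] For each $\sigma \in \calK$, the form $\prod_{i}(g - c_{i})\cdot\sigma$ is a finite sum of forms
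			$f^{0}\,df^{1} \wedge df^{2}$ with $f^{0}, f^{1}, f^{2} \in \calA$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let $F = (F^{1}, \dots, F^{n})$ be a CR embedding of $M$.
	Since $F$ is an immersion, the forms $dF^{i} \wedge dF^{j} \in \calK$ have no common zero.
	By Lemma~\ref{lem:division}, the submodule $\calK'$ they generate has finite codimension in $\calK$.
	Consider
	\[
		J = \{ f \in \calA \mid f\calO \subset \calA,\ f\calK \subset \calK' \}.
	\]
	This is an ideal of $\calO$.
	It has finite codimension,
	because it is the kernel of the action of $\calA$ on $(\calO/\calA) \oplus (\calK/\calK')$.
	For $f \in J$, the identity $f^{2}\,dF^{i} = f\,d(f F^{i}) - f F^{i}\,df$ shows that
	every element of $f^{5}\calK \subset f^{4}\calK'$ is a sum as in (ii).

	The polynomials $q$ on $\bbC^{n}$ with $q \circ F \in J$ form an ideal of finite codimension.
	Its zero set is contained in a non-empty finite set $\Sigma$.
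	Let $\ell$ be a linear function on $\bbC^{n}$ and put $g = \ell \circ F$.
	By the Nullstellensatz, a power of $\prod_{y \in \Sigma}(g - \ell(y))$ lies in $J$.
	So (ii) holds if the $c_{i}$ are the numbers $\ell(y)$, each repeated sufficiently often.

	It remains to choose $\ell$.
	Fix $y \in \Sigma$.
	The map $(x, \ell) \mapsto \ell(F(x) - y)$ is a submersion where $F(x) \neq y$.
	By Sard's theorem, for almost every $\ell$ the number $\ell(y)$ is a regular value of $g$ on $M \setminus F^{-1}(y)$.
	At a regular point we have $Z_{1} g \neq 0$, since otherwise $dg = (T g)\,\theta$ has real rank at most one.
	The set $F^{-1}(y)$ has at most one point, and $Z_{1} F \neq 0$ there.
	Hence almost every $\ell$ gives a non-constant $g$ satisfying (i).
\end{proof}

The next lemma is the only comparison between $X_{k}$ and $X$ that we need.

\begin{lemma}
\label{lem:currents}
	Suppose that $F_{k} \in (\calO_{k})^{n}$ converges to $F \in \calO^{\oplus n}$ in $C^{1}(M)$.
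	Then $\int_{X_{k}} F_{k}^{\ast}\Xi \to \int_{X} F^{\ast}\Xi$ for every continuous $(2,2)$-form $\Xi$ on $\bbC^{n}$.
\end{lemma}

\begin{proof}
	The constant $(1,1)$-forms are spanned by the forms $\I\,d\ell \wedge d\bar{\ell}$ with $\ell$ linear.
	So we may assume that $\Xi = \xi\,\pi^{\ast}dV$,
	where $\xi$ is continuous, $\pi \colon \bbC^{n} \to \bbC^{2}$ is linear, and $dV$ is the Euclidean volume form.
	Write $X_{\infty} = X$, $F_{\infty} = F$, and $\pi_{k} = \pi \circ F_{k}$.
	The area formula gives
	\begin{equation}
	\label{eq:area}
		\int_{X_{k}} F_{k}^{\ast}\Xi = \int_{\bbC^{2}} \sum_{x \in \pi_{k}^{-1}(z)} \xi(F_{k}(x))\,dV(z).
	\end{equation}

	Almost every $z$ is, for all $k \leq \infty$, a regular value of $\pi_{k}$ outside $\pi_{k}(M)$.
	Fix such a point.
	Let $\nu_{k}(z)$ be the cardinality of the finite set $\pi_{k}^{-1}(z)$,
	and let $\beta_{z}$ be the Bochner--Martinelli $(2,1)$-form with pole at $z$.
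	For a holomorphic polynomial $q$, the form $q(F_{k})\,\pi_{k}^{\ast}\beta_{z}$ is closed off $\pi_{k}^{-1}(z)$.
	So Stokes' theorem and the Bochner--Martinelli formula give
	\[
		\sum_{x \in \pi_{k}^{-1}(z)} q(F_{k}(x)) = \int_{M} q(F_{k})\,\pi_{k}^{\ast}\beta_{z}.
	\]
	The right-hand side converges to its value for $k = \infty$.
	Taking $q = 1$ shows that $\nu_{k}(z) = \nu_{\infty}(z)$ for large $k$.
	By the maximum principle, all the sets $F_{k}(\ovX_{k})$ lie in a fixed ball.
	An unordered finite tuple in $\bbC^{n}$ is determined by the sums of holomorphic polynomials over it.
	Hence the tuples $(F_{k}(x))_{x \in \pi_{k}^{-1}(z)}$ converge to the one for $k = \infty$.

	The integrand in \eqref{eq:area} thus converges almost everywhere, and it is bounded by $C\nu_{k}$.
	If $\gamma$ is a primitive of $dV$, then
	$\int\nu_{k}\,dV = \int_{M}\pi_{k}^{\ast}\gamma$ converges to $\int\nu_{\infty}\,dV$.
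	The generalized dominated convergence theorem finishes the proof.
\end{proof}

We can now prove the central result of the paper.

\begin{proposition}
\label{prop:limit}
	Let $v_{k} \in \calB^{1}_{k}$, and suppose that $\norm{v_{k}} + \norm{D_{k}^{\ast} v_{k}}$ is bounded.
	Then a subsequence converges, strongly in $L^{2}$ and weakly in $W^{1}$, to a form $v$ with $\Pi v \in \calH$.
\end{proposition}

\begin{proof}
	By approximation, we may assume that $v_{k} \in \calB_{k}$.
	By \eqref{eq:uniform}, a subsequence converges in the stated sense to some $v \in W^{1}$.
	Pass to a further subsequence as in Lemma~\ref{lem:algebra}.
	In view of Lemma~\ref{lem:H}~(ii), we must show that $\int_{M} v \wedge \sigma = 0$
	for every holomorphic two-form $\sigma$ on $\ovX$.

	Take $g$ and $c_{i}$ from Lemma~\ref{lem:denominator},
	and let $h$ be a non-zero constant multiple of $\prod_{i}(g - c_{i})$ with $\abs{h} \leq 1/2$.
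	Then
	\[
		h\sigma = \sum_{l} f^{l,0}\,df^{l,1} \wedge df^{l,2}, \qquad f^{l,j} \in \calA,
	\]
	on $M$, and hence on $\ovX$.
	The proof of that lemma also shows that $h \in J \subset \calA$.
	Choose $h_{k}, f^{l,j}_{k} \in \calO_{k}$ converging to $h, f^{l,j}$ in $C^{1}(M)$;
	then $\abs{h_{k}} \leq 1$ for large $k$.
	For $0 < \eps \leq 1/2$, define $(2,0)$-forms on $\ovX_{k}$ by
	\[
		\rho_{k} = \sum_{l} f^{l,0}_{k}\,df^{l,1}_{k} \wedge df^{l,2}_{k},
		\qquad
		\sigma_{k,\eps} = \frac{\bar{h}_{k}\,\rho_{k}}{\abs{h_{k}}^{2} + \eps^{2}}.
	\]
	Note that $d\sigma_{k,\eps} = \psi_{\eps}(h_{k})\,d\bar{h}_{k} \wedge \rho_{k}$.

	Let $a_{k}$ be the extension of $v_{k}$ to $\ovX_{k}$ given by Proposition~\ref{prop:Paneitz}.
	The form $da_{k} \wedge \sigma_{k,\eps}$ vanishes by type, so Stokes' theorem yields
	\[
		\int_{M} a_{k} \wedge \sigma_{k,\eps}
		= \int_{X_{k}}\psi_{\eps}(h_{k})\,d\bar{h}_{k} \wedge a_{k} \wedge \rho_{k}.
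	\]
	By the Cauchy--Schwarz inequality,
	\[
		\Bigl\lvert \int_{M} a_{k} \wedge \sigma_{k,\eps} \Bigr\rvert^{2}
		\leq \int_{X_{k}}\psi_{\eps}(h_{k})\,\abs{d\bar{h}_{k} \wedge a_{k}}^{2}
			\int_{X_{k}}\psi_{\eps}(h_{k})\,\abs{\rho_{k}}^{2}.
	\]
	Fix $\eps$ and let $k \to \infty$.
	The left-hand side involves $a_{k}$ only through $v_{k}$, and $\sigma_{k,\eps}$ converges uniformly on $M$.
	Apply Proposition~\ref{prop:weighted} on $X_{k}$ to the first factor on the right,
	and Lemma~\ref{lem:currents} to the second.
	We obtain
	\begin{equation}
	\label{eq:main}
	\begin{split}
		&\Bigl\lvert \int_{M}\frac{\abs{h}^{2}}{\abs{h}^{2} + \eps^{2}}\,v \wedge \sigma \Bigr\rvert^{2} \\
		&\qquad \leq C\Bigl( \abs{\log\eps}
				+ \Bigl\lVert \frac{\abs{h}\,\abs{dh}}{\abs{h}^{2} + \eps^{2}}\,v \Bigr\rVert \Bigr)
			\int_{X}\psi_{\eps}(h)\,\abs{h}^{2}\abs{\sigma}^{2},
	\end{split}
	\end{equation}
	with $C$ independent of $\eps$.
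	This inequality involves only $M$ and $X$.

	Choose $0 < \eta \leq 1$ so small that $\abs{h}^{-2\eta}$ is integrable on $\ovX$.
	This is possible near an interior point because $h$ is holomorphic and not identically zero,
	and near a boundary point because $g$ is a submersion at the zeros of $h$ on $M$.
	Since $\psi_{\eps}(h)\abs{h}^{2} \leq \min(1, \eps^{2}\abs{h}^{-2}) \leq \eps^{2\eta}\abs{h}^{-2\eta}$,
	the last integral in \eqref{eq:main} is $O(\eps^{2\eta})$.
	On $M$ we have $\abs{dh} \leq C\abs{h}\sum_{i}\abs{g - c_{i}}^{-1}$, and therefore
	\[
		\frac{\abs{h}\,\abs{dh}}{\abs{h}^{2} + \eps^{2}}
		\leq C\,\frac{\abs{h}^{\eta}}{\eps^{\eta}}\sum_{i}\abs{g - c_{i}}^{-1}
		\leq C'\eps^{-\eta}\sum_{i}\abs{g - c_{i}}^{\eta - 1}.
	\]
	By Lemma~\ref{lem:Hardy}, the expression in parentheses in \eqref{eq:main} is $O(\eps^{-\eta})$.
	The right-hand side of \eqref{eq:main} is thus $O(\eps^{\eta})$.
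	Since $h \neq 0$ almost everywhere on $M$, letting $\eps \to 0$ gives $\int_{M} v \wedge \sigma = 0$.
\end{proof}

\section{Small eigenvalues of Kohn Laplacian}
\label{section:eigenvalues}

We first construct the extremal deformations.
The theorem of Bogomolov and de Oliveira~\cite{BdO97} states that
a relatively compact strictly pseudoconvex surface without exceptional curves of the first kind
has arbitrarily small deformations that contain no compact curve, and hence are Stein.

\begin{proposition}
\label{prop:Stein-deformation}
	There are embeddable deformations $\varphi_{k} \to 0$ in $C^{\infty}$ such that $p_{g}(M_{k}) = 0$
	and every $v \in \calH$ is a $C^{\infty}$-limit of forms $v_{k} \in D_{k}C^{\infty}(M)$.
\end{proposition}

\begin{proof}
	Apply the theorem just quoted to a domain slightly larger than $X$.
	We obtain complex structures $J_{k}$ near $\ovX$ that converge smoothly to the given one
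	and make $X$ a strictly pseudoconvex Stein domain.
	By Gray's theorem, after pulling back by diffeomorphisms tending to the identity,
	we may assume that they all induce the contact structure $\Ker\theta$ on $M$.
	They then define embeddable deformations $\varphi_{k} \to 0$ with $p_{g}(M_{k}) = 0$.

	Write $v = a_{b}$ with $\delb a = 0$.
	Let $\delb_{k}$ be the $\delb$-operator of $J_{k}$, and let $a'_{k}$ be the $(0,1)$-part of $a$ for $J_{k}$.
	Then $a'_{k} \to a$ and $\delb_{k} a'_{k} \to 0$ in $C^{\infty}(\ovX)$.
	Choose a smoothly convergent sequence of $J_{k}$-Hermitian metrics, and consider the Dirichlet problem
	\[
		\delb_{k}\delb_{k}^{\ast} b_{k} = \delb_{k} a'_{k}, \qquad b_{k} = 0 \text{ along } M,
	\]
	for $(0,2)$-forms $b_{k}$.
	It is elliptic and self-adjoint.
	The limiting problem has trivial kernel:
	an element of the kernel satisfies $\delb^{\ast} b = 0$,
	so its conjugate is a holomorphic two-form vanishing along $M$.
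	Hence, for large $k$, the problems are uniquely solvable with uniform estimates in each Sobolev space,
	and $b_{k} \to 0$ in $C^{\infty}(\ovX)$.
	The forms $a_{k} = a'_{k} - \delb_{k}^{\ast} b_{k}$ are $\delb_{k}$-closed and converge to $a$.
	They are $\delb_{k}$-exact on $\ovX$ by (F2), so we can take $v_{k} = (a_{k})_{b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
	Put $p = p_{g}(M)$.
	Suppose that \eqref{eq:count} fails for embeddable deformations $\varphi_{k} \to 0$ in $C^{4}$.
	Consider the span of $\calH_{k}$ and the forms $D_{k} u$,
	where $u$ runs over the eigenfunctions of $D_{k}^{\ast}D_{k}$ with eigenvalue in $(0, c]$.
	This subspace of $\calB_{k}$ has dimension $p_{g}(M_{k}) + n_{c}(M_{k}) \geq p + 1$,
	and its elements satisfy $\norm{D_{k}^{\ast} v}^{2} \leq c\norm{v}^{2}$.
	Choose $p + 1$ orthonormal elements in it, and apply Proposition~\ref{prop:limit} to each of them.
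	The limits are orthonormal, and they span a space $V \subset W^{1}$ with $\Pi V \subset \calH$.
	By \eqref{eq:perturbation} and weak lower semicontinuity, $\norm{D^{\ast} v}^{2} \leq c\norm{v}^{2}$ on $V$.
	Since $\dim\calH = p$, some non-zero $v \in V$ satisfies $\Pi v = 0$; that is, $v \in \Ran D$.
	Then \eqref{eq:min-max} gives $\lambda_{1}(M) \leq c$, contrary to the choice of $c$.

	For the second assertion, take $\varphi_{k}$ from Proposition~\ref{prop:Stein-deformation},
	and approximate a basis of $\calH$ by elements of $D_{k}C^{\infty}(M)$.
	For large $k$ these span a $p$-dimensional space,
	on which $\norm{D_{k}^{\ast} v} \leq o(1)\norm{v}$ because $D^{\ast}\calH = 0$.
	The claim follows from \eqref{eq:min-max} on $M_{k}$.
\end{proof}

\begin{corollary}
\label{cor:rank}
	Let $s \geq 5$.
	If $\varphi$ is embeddable and sufficiently $C^{s-1}$-small, then $\rank E_{\varphi} \leq p_{g}(M)$.
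\end{corollary}

\begin{proof}
	Fix $0 < c < \lambda_{1}(M)$.
	Lemma~\ref{lem:rank}, \eqref{eq:range}, and \eqref{eq:min-max} give
	$\rank E_{\varphi} \leq n_{c}(M_{\varphi})$ for small $\varphi$.
	Now use \eqref{eq:count}.
\end{proof}

\section{Stable CR holomorphic functions}
\label{section:stable}

In this section, $\varphi_{k} \to 0$ in $C^{\infty}$ are embeddable deformations, $s \geq 5$ is fixed, and $k$ is large.
The operator $E_{k}$ behaves asymptotically like a derivation with values in $H^{1}(X, \calO_{X})$.
Indeed, $W^{s}$ is an algebra, so \eqref{eq:ES} and the Leibniz rule give
\begin{equation}
\label{eq:Leibniz}
	E_{k}S(R_{k} g \cdot R_{k} g') = \Pi_{k}(R_{k} g \cdot E_{k} g' + R_{k} g' \cdot E_{k} g),
	\qquad g, g' \in \calO^{s}.
\end{equation}
Moreover, the values of $E_{k}$ are almost annihilated by $\fraka$, in the following sense.

\begin{lemma}
\label{lem:annihilation}
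	If continuous functions $u_{k}$ converge uniformly to $f \in \fraka$, then
	\[
		\sup\{ \norm{\Pi_{k}(u_{k} v)} \mid v \in \Ran E_{k},\ \norm{v} \leq 1 \} \to 0.
	\]
\end{lemma}

\begin{proof}
	Let $v_{k} \in \Ran E_{k}$ with $\norm{v_{k}} \leq 1$.
	By Lemma~\ref{lem:rank} and Proposition~\ref{prop:limit},
	every subsequence has a further subsequence that converges in $L^{2}$ to some $v$ with $\Pi v \in \calH$.
	By \eqref{eq:range}, $v = \Pi v$.
	Along this subsequence $\Pi_{k}(u_{k} v_{k}) \to \Pi(f v)$, which is zero by Lemma~\ref{lem:H}~(iii).
\end{proof}

\begin{theorem}
\label{thm:stable-ideal}
	Let $p = p_{g}(M)$.
	Every function in the ideal $\fraka^{2^{p}}$ is stable.
\end{theorem}

\begin{proof}
	By \eqref{eq:distance} and a diagonal argument in $s$, it is enough to show that
	$\operatorname{dist}_{W^{s}}(f, \Ker E_{k}) \to 0$ for $f \in \fraka^{2^{p}}$.
	By Corollary~\ref{cor:rank}, we may split the sequence into finitely many subsequences
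	and assume that $\rank E_{k} = r \leq p$ for all $k$.
	Take a singular value decomposition
	\[
		E_{k} g = \sum_{i=1}^{r} t_{i,k}\,\langle g, e_{i,k}\rangle_{s}\,v_{i,k},
		\qquad
		t_{1,k} \geq \dots \geq t_{r,k} > 0,
	\]
	with $(e_{i,k})_{i}$ orthonormal in $\calO^{s}$ and $(v_{i,k})_{i}$ orthonormal in $L^{2}$.
	We prove by induction on $j = 0, \dots, r$ that
	\begin{equation}
	\label{eq:induction}
		\langle f, e_{i,k}\rangle_{s} \to 0
		\qquad \text{for all } f \in \fraka^{2^{j}} \text{ and } 1 \leq i \leq j.
	\end{equation}
	The case $j = r$ gives the theorem, and the case $j = 0$ is empty.

	Assume \eqref{eq:induction} for some $j < r$, and let $f, f' \in \fraka^{2^{j}}$.
	Let $g_{k}$ and $g'_{k}$ be their projections onto the orthogonal complement of $e_{1,k}, \dots, e_{j,k}$.
	Then $g_{k} \to f$ and $g'_{k} \to f'$ in $W^{s}$,
	while $\norm{E_{k} g_{k}}$ and $\norm{E_{k} g'_{k}}$ are $O(t_{j+1,k})$.
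	The functions $q_{k} = S(R_{k} g_{k} \cdot R_{k} g'_{k})$ converge to $f f'$ in $W^{s}$.
	Since $R_{k} g_{k}$ and $R_{k} g'_{k}$ converge uniformly to elements of $\fraka$,
	\eqref{eq:Leibniz} and Lemma~\ref{lem:annihilation} give $\norm{E_{k} q_{k}} = o(t_{j+1,k})$.
	Therefore
	\[
		\abs{\langle q_{k}, e_{i,k}\rangle_{s}} \leq \frac{\norm{E_{k} q_{k}}}{t_{i,k}} \to 0
		\qquad (1 \leq i \leq j + 1).
	\]
	The same limit holds with $f f'$ in place of $q_{k}$.
	Such products span $\fraka^{2^{j+1}}$, so the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable-embedding}]
	By Lemma~\ref{lem:H}~(iii) and compactness,
	there are $f^{1}, \dots, f^{m} \in \fraka^{2^{p}}$ with no common zero on $M$.
	Let $(F^{1}, \dots, F^{n})$ be any CR embedding.
	The map with components $f^{j}$ and $f^{j}F^{l}$ is again an embedding,
	since $F^{l} = (f^{j}F^{l})/f^{j}$ wherever $f^{j} \neq 0$.
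	It is stable by Theorem~\ref{thm:stable-ideal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
	Theorem~\ref{thm:count} shows that (ii) and (iii) are equivalent.
	If (iii) holds, then $\fraka = \calO$, and (i) follows from Theorem~\ref{thm:stable-ideal}.

	Now assume (i), and suppose that $p_{g}(M) > 0$.
	Every $f \in \calO$ is a component of an embedding, and so is stable.
	Take $s = 5$ and the sequence $\varphi_{k}$ of Proposition~\ref{prop:Stein-deformation}.
	For $0 \neq v \in \calH$, choose smooth functions $u_{k}$ with $D_{k} u_{k} \to v$.
	Then $E_{k}S u_{k} = \Pi_{k}D_{k} u_{k} \to v$ by \eqref{eq:ES}.
	So the operator norm $t_{k}$ of $E_{k} \colon \calO^{5} \to L^{2}$ is positive for large $k$.

	By stability and \eqref{eq:distance}, we have $\norm{E_{k} f} = o(t_{k})$ for each $f \in \calO$.
	By density, $t_{k}^{-1}E_{k} \to 0$ strongly on $\calO^{5}$.
	Choose $f^{1}, \dots, f^{m} \in \fraka$ with no common zero on $M$.
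	By \eqref{eq:Leibniz} and Lemma~\ref{lem:annihilation},
	\[
		\norm{E_{k}S(R_{k} f^{j} \cdot R_{k} g)}
		\leq \norm{\Pi_{k}(R_{k} f^{j} \cdot E_{k} g)} + C\norm{E_{k} f^{j}}
		= o(t_{k})
	\]
	uniformly for $g$ in the unit ball of $\calO^{5}$.
	Also $S(R_{k} f^{j} \cdot R_{k} g) \to f^{j} g$ in $W^{5}$ uniformly on this ball.
	Hence $\norm{E_{k}(f^{j} g)} = o(t_{k})$ uniformly on it.

	Lemma~\ref{lem:division} gives $g = \sum_{j} f^{j}B_{j} g + \Theta g$,
	where $B_{j}$ is bounded and $\Theta$ is compact on $\calO^{5}$.
	Strong convergence implies that $t_{k}^{-1}E_{k}\Theta \to 0$ in norm.
	Altogether $t_{k} = o(t_{k})$, which is absurd.
	Thus (i) implies (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Stein}]
	The domain is Stein of dimension two, so $M$ is connected and $p_{g}(M) = 0$.
	Realize $Y$ as a closed submanifold of some $\bbC^{N}$,
	and let $r$ be a holomorphic retraction of a neighborhood onto $Y$~\cite{DG60}.
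	By Theorem~\ref{thm:stability},
	the inclusion $M \to \bbC^{N}$ is a $C^{\infty}$-limit of CR maps $F_{k} \colon M_{\varphi_{k}} \to \bbC^{N}$.
	For large $k$, the maps $r \circ F_{k}$ are the required embeddings.
\end{proof}

\section{Examples}
\label{section:examples}

\begin{example}
\label{ex:Fermat}
	Let $M$ be the intersection of $\{ z_{1}^{d} + z_{2}^{d} + z_{3}^{d} = 1 \}$ with a large sphere in $\bbC^{3}$.
	Its filling is the Milnor fiber of the cone over the Fermat curve.
	By Durfee's formula~\cite{Dur78}, the bound \eqref{eq:Epstein} equals $\binom{d}{3}$.
	Theorem~\ref{thm:count} shows that in fact no small eigenvalue occurs.
	By Corollary~\ref{cor:Stein},
	every small embeddable deformation of $M$ is obtained by moving $M$ inside the same affine surface.
\end{example}

\begin{example}
	Let $L$ be a positive Hermitian line bundle over a compact Riemann surface $\Sigma$ of genus $g$,
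	and let $M$ be the unit circle bundle of $L^{-1}$.
	Expansion in the fiber variable gives
	\[
		p_{g}(M) = \sum_{m \geq 0}\dim H^{1}(\Sigma, L^{m}).
	\]
	Hence $M$ is stable if and only if $g = 0$.
	The instability discovered in \cite{CL92} is thus present for every $L$ once $g \geq 1$.
	If $\deg L > 2g - 2$, the largest possible number of small eigenvalues is exactly $g$.
\end{example}

\begin{example}
	Suppose that $M$ is embeddable and $\Scal > 0$.
	A non-zero $v \in \calH$ would satisfy $P[v] < 0$, contrary to \eqref{eq:Paneitz}.
	So $p_{g}(M) = 0$, and the stability that follows from \cite{CCY12,Tak20} is a case of Theorem~\ref{thm:stability}.
\end{example}

\section{Concluding remarks}
\label{section:remarks}

When $p_{g}(M) = 0$, Corollary~\ref{cor:rank} says that $E_{\varphi} = 0$ for all small embeddable $\varphi$.
A CR holomorphic function $f$ then deforms to the explicit CR function $R_{\varphi} f \in W^{s}$, and
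\[
	\norm{R_{\varphi} f - f}_{s} \leq C_{s}\norm{\varphi}_{C^{s-1}}\norm{f}_{s}.
\]
The neighborhood on which this holds comes from a compactness argument, so our proof does not estimate its size.

\begin{problem}
	Can one bound the size of the neighborhood in Theorem~\ref{thm:count} from below in terms of the geometry of $X$?
\end{problem}

In general, the stable functions form a subalgebra of $\calO$.
It contains $\fraka^{2^{p}}$ with $p = p_{g}(M)$, and it is all of $\calO$ only when $p = 0$.
We do not know how far the exponent $2^{p}$ is from being optimal.

\begin{problem}
	Can the algebra of stable functions be described in terms of the singularities of the Stein filling?
\end{problem}

\end{document}
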